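\documentclass[11pt]{amsart}
\usepackage[height=210mm,width=145mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fb}{\overline{F}}
\newcommand{\Phib}{\overline{\Phi}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Diff}{\sf Diff}
\DeclareMathOperator{\Rep}{\sf Rep}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
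\DeclareMathOperator{\tr}{tr}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}

\begin{document}

\title[The absolute differential Galois group]{The absolute differential Galois group of a finitely generated differential field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Tannakian category of differential modules over every differential field $F$ of characteristic zero which is finitely generated over its field of constants $K\ne F$. The field $K$ is arbitrary. The category consists of the semilinear representations of $N\rtimes\Gamma$, where $\Gamma$ is the absolute Galois group of $F$ and $N$ is an explicit connected proalgebraic group which depends only on $\Gamma$ and its action on $\overline{K}$. In particular, the category does not depend on the derivation. This is the counterpart of Matzat's conjecture for arbitrary constants and arbitrary transcendence degree. It reduces differential embedding problems, and the existence of Picard-Vessiot extensions, to ordinary Galois cohomology.
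\end{abstract}

\maketitle

\section{Introduction}

Which linear algebraic groups are differential Galois groups over a given differential field $F$, and how do they fit together?

A complete answer is a description of the Tannakian category $\Diff(F)$ of differential modules over $F$. Its Tannakian group, when it exists over the field of constants $K$, is the absolute differential Galois group of $F$. For curves over algebraically closed constants, the answer was conjectured by Matzat. The proof was completed by Feng and Wibmer \cite{FW}, building on \cite{BHHW1,BHHW2,Wib}.

\begin{theo}[\cite{FW}]\label{matzat}
Let $K$ be algebraically closed of characteristic zero and let $F$ be a function field in one variable over $K$ with a nonzero $K$-derivation. Then the absolute differential Galois group of $F$ is the free proalgebraic group on a set of cardinality $|F|$.
\end{theo}

This contains the solution of the inverse problem over such fields \cite{TT,MS,Har}. For a regular singular analogue see \cite{BW}. For other constants, the known results concern single groups and single embedding problems. Dyckerhoff \cite{Dyc} realized every real linear algebraic group over $\R(z)$. Bachmayr, Harbater, Hartmann and Pop \cite{BHHP} solved all split embedding problems over $K(z)$ when $K$ is large and of infinite transcendence degree over $\Q$. To our knowledge, the group itself has not been determined for function fields over other constants, or in transcendence degree greater than one.

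In this paper we determine $\Diff(F)$ for all finitely generated differential fields, in terms of their ordinary Galois theory. Let $\Gamma$ be the absolute Galois group of $F$. It acts on the algebraic closure $C$ of $K$. For an infinite cardinal $\kappa$ we form the connected proalgebraic group
\[
N_\kappa=U\rtimes(T\times S)
\]
over $C$, with a semilinear action of $\Gamma$, as follows (see Definition \ref{standard}).
\begin{itemize}
\item $T$ is the protorus whose character group is the direct sum of $\kappa$ copies of each irreducible continuous representation of $\Gamma$ over $\Q$.
\item $S$ is the product of $\kappa$ copies of each simply connected semisimple group with a continuous semilinear action of $\Gamma$ which is transitive on the simple factors.
\item $U$ is the free prounipotent group on $\kappa$ copies of each irreducible semilinear representation of $(T\times S)\rtimes\Gamma$.
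\end{itemize}

\begin{theo}\label{intro.main}
Let $F$ be a differential field of characteristic zero which is finitely generated, as a differential field, over its field of constants $K\neq F$. Put $\kappa=|K|$. Then $\Diff(F)$ is equivalent, as a $K$-linear tensor category, to the category of semilinear representations of $N_\kappa\rtimes\Gamma$ over $C$.
\end{theo}

If $K$ is algebraically closed, this says that the absolute differential Galois group is $N_\kappa\rtimes\Gamma$. For $F=K(z)$ with $K$ arbitrary, the group is a $K$-form of $N_\kappa\rtimes\Gal(\Fb/C(z))$. The theorem applies to $\Q(z)$, to $\C(z,e^z)$ and to fields of differential rational functions. For $\R(z)$ the group $\Gamma$ was computed by Krull and Neukirch \cite{KN}, so in this case the description is complete. In general we take $\Gamma$ as given. Thus we do not decide which finite groups occur over $\Q(z)$. Our equivalence depends on choices and gives no control over singularities.

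The derivation does not enter the definition of $N_\kappa$. This leads to a classification.

\begin{cor}\label{intro.class}
Let $F_1$ and $F_2$ be as in Theorem \ref{intro.main}, with the same field of constants $K$. Then $\Diff(F_1)$ and $\Diff(F_2)$ are equivalent as $K$-linear tensor categories if and only if the absolute Galois groups of $F_1$ and $F_2$ are isomorphic over that of $K$.
\end{cor}

Section \ref{basic} fixes the language, and Section \ref{descent} contains two descent lemmas. In Section \ref{structure} we show that for \emph{every} differential field of characteristic zero, $\Diff(F)$ is described by a group of the above shape, with unknown multiplicities in place of $\kappa$. This already answers the question of the existence of Picard-Vessiot extensions, for which sufficient conditions were given in \cite{Dyc,CHP,KP}:

\begin{cor}\label{intro.exist}
Let $F$ be any differential field of characteristic zero. Then $\Diff(F)$ has a fibre functor over $K$ if and only if $\Gamma\to\Gal(C/K)$ has a continuous section.
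\end{cor}

Sections \ref{places} and \ref{local} provide valuations and local equations. We use them in Section \ref{main} to show that all multiplicities are equal to $\kappa$. The argument also covers fields of meromorphic functions and the fields $k((x,y))$.

In Section \ref{embedding} we deduce that a differential embedding problem is solvable exactly when the underlying torsor has a geometrically connected lift. For curves over large fields this takes the following form.

\begin{cor}\label{intro.large}
Let $F$ be a differential function field in one variable over a large field of constants $K$. A differential embedding problem over $F$ is solvable if and only if the underlying torsor lifts. If $K$ is real closed, it suffices that the torsor lifts over every real closure of $F$.
\end{cor}

This removes the hypothesis on the transcendence degree from \cite{BHHP} and includes nonsplit problems. For algebraically closed $K$ it reproves \cite[Theorem A]{FW}, the statement to which Theorem \ref{matzat} had been reduced, without specializing differential equations.

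Several ideas come from earlier work. Splitting the inverse problem along a Levi decomposition goes back to Kovacic \cite{Kov} and Mitschi and Singer \cite{MS}, and Hartmann \cite{Har} did so equivariantly. Local conditions which force a large Galois group are used in \cite{Kat,CMS}. Magid \cite{Mag} proved that the maximal prounipotent differential Galois group is free, and our treatment of $U$ follows the pattern of relative completions \cite{HM}. Lemma \ref{constant} is a variant of the reduction of torsors to finite subgroups \cite{CGR}.

\section{Basic constructions}\label{basic}

All fields have characteristic zero. We fix a differential field $(F,\partial)$ with constants $K$ and an algebraic closure $\Fb$. The field of constants $C$ of $\Fb$ is an algebraic closure of $K$. Put
\[
\Gamma=\Gal(\Fb/F),\qquad \Gamma_0=\Gal(\Fb/FC),\qquad \Gamma_K=\Gal(C/K)=\Gamma/\Gamma_0 .
\]
An action of $\Gamma$ on a set is {\bf continuous} if all stabilizers are open. Cocycles are continuous and satisfy $\xi_{\sigma\tau}=\xi_\sigma\sigma(\xi_\tau)$. Lie algebras are denoted by the corresponding gothic letters. A differential module $(M,D)$ is finite-dimensional, and we write $H^1(M)=M/DM$.

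A {\bf Picard-Vessiot ring} over $F$ is a $\partial$-simple $F$-algebra with constants $K$ which is generated by the entries of a fundamental matrix and the inverse of its determinant. Its spectrum is a torsor under its Galois group, a linear algebraic group over $K$ \cite[Section 2]{Dyc}.

We use three classical facts about a differential field $E$ with algebraically closed constants $C$. See \cite[Chapters 1 and 2]{PS} and \cite[Section 1]{Kat}.
\begin{itemize}
\item[(P1)] Let $G$ be a linear algebraic group over $C$ and $B\in\g\otimes E$. The Galois group of $\partial y=By$ can be identified with a closed subgroup $H\subset G$ such that, for each representation $V$ of $G$, the solution space of $(V\otimes E,\partial-B)$ is $V|_H$. Passing to solution spaces is a fully faithful tensor functor, and it matches submodules with subrepresentations.
\item[(P2)] If $E$ is algebraically closed, all Galois groups are connected. A module with Galois group $H$ and solution space $V$ is then isomorphic to $(V\otimes E,\partial-B)$ for some $B\in\h\otimes E$.
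\item[(P3)] If $E'\supset E$ is a differential field with algebraically closed constants $C'$, the Galois group of a module over $E'$ is a closed subgroup of $H_{C'}$, where $H$ is its Galois group over $E$. If $E'/E$ is algebraic, this subgroup contains $H^0$.
\end{itemize}

Let $V$ be a $C$-vector space with a continuous semilinear action of $\Gamma$. We put
\[
V_F=(V\otimes_C\Fb)^\Gamma .
\]
By Galois descent, $V_F\otimes_F\Fb=V\otimes_C\Fb$. The operator $1\otimes\partial$ preserves $V_F$, and we again call it $\partial$.

A {\bf $\Gamma$-group} is an affine group scheme $G$ over $C$ with a continuous semilinear action of $\Gamma$ on the Hopf algebra $C[G]$. It is a projective limit of algebraic $\Gamma$-groups, and $\g_F$ denotes the projective limit of the corresponding Lie algebras over $F$. We write $\Rep(G\rtimes\Gamma)$ for the category of finite-dimensional representations of $G$ with a compatible continuous semilinear action of $\Gamma$. It is a rigid abelian tensor category with $\End(\one)=K$. Each $A\in\g_F$ defines an exact $K$-linear tensor functor
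\[
\Phi_A:\Rep(G\rtimes\Gamma)\longrightarrow\Diff(F),\qquad V\mapsto (V_F,\partial-A).
\]

\begin{lem}\label{average}
\begin{enumerate}
\item A $\Q$-vector space with a continuous linear action of $\Gamma$ is semisimple, and its first cohomology vanishes.
\item If the $\Gamma$-group $G$ is proreductive, then $\Rep(G\rtimes\Gamma)$ is semisimple.
\item A connected algebraic $\Gamma$-group has a $\Gamma$-stable Levi subgroup.
\end{enumerate}
\end{lem}
\begin{proof}
A continuous affine action of $\Gamma$ on an affine space over $\Q$ fixes the barycentre of any orbit. Together with Maschke's theorem this gives (1). For (2), apply the remark to the space of $G$-equivariant splittings of an exact sequence. In (3), let $U$ be the unipotent radical. If $U$ is abelian, the Levi subgroups form an affine space under a quotient of $U(C)$, so one of them is stable. In general, take the preimage of a stable Levi subgroup of $G/[U,U]$ and use induction on $\dim U$.
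\end{proof}

We call a $\Gamma$-group {\bf minimal} if it is a nontrivial simply connected semisimple algebraic group and $\Gamma$ permutes its simple factors transitively.

\begin{defi}\label{standard}
A {\bf standard} $\Gamma$-group is a group $N=U\rtimes L$ obtained as follows.
\begin{enumerate}
\item $L=T\times\prod_{i\in I}S_i$. Here the $S_i$ are minimal, and $T=\Spec C[X]$ for a $\Q$-vector space $X$ with a continuous linear action of $\Gamma$.
\item $(V_j)_{j\in J}$ is a family of simple objects of $\Rep(L\rtimes\Gamma)$. The group $U$ is the projective limit of the unipotent groups whose Lie algebras are the free nilpotent Lie algebras on $\bigoplus_{j\in J_0}V_j$, for $J_0\subset J$ finite.
\end{enumerate}
We write $N_\kappa$ for the standard group in which every irreducible continuous $\Q$-representation of $\Gamma$ has multiplicity $\kappa$ in $X$, every minimal $\Gamma$-group occurs $\kappa$ times among the $S_i$, and every simple object of $\Rep(L\rtimes\Gamma)$ occurs $\kappa$ times among the $V_j$.
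\end{defi}

Up to isomorphism, $N_\kappa$ depends only on $\kappa$ and on $\Gamma$ with its action on $C$.

Let $U'$ be a unipotent algebraic group with compatible actions of $L$ and $\Gamma$. An equivariant homomorphism $U\to U'$ is the same as a family of morphisms $V_j\to\fu'$ in $\Rep(L\rtimes\Gamma)$, almost all zero. Likewise, an object of $\Rep(N\rtimes\Gamma)$ is a pair $(V,(\phi_j))$. Here $V$ is an object of $\Rep(L\rtimes\Gamma)$, and the $\phi_j:V_j\to V^*\otimes V$ are morphisms, almost all zero, whose images are strictly triangular in some basis of $V$.

\section{Galois descent to the constants}\label{descent}

The first lemma moves cocycles from $\Fb$ to $C$.

\begin{lem}\label{constant}
Let $G$ be an algebraic $\Gamma$-group and $Q$ a $\Gamma$-stable closed normal subgroup. Let $\xi:\Gamma\to G(\Fb)$ be a cocycle with values in $Q(\Fb)G(C)$. Then there is $q\in Q(\Fb)$ such that $q^{-1}\xi_\sigma\sigma(q)\in G(C)$ for all $\sigma$.
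\end{lem}
\begin{proof}
Since $Q(\Fb)=Q^0(\Fb)Q(C)$, we may assume that $Q$ is connected. The twisted action $\sigma*g=\xi_\sigma\sigma(g)\xi_\sigma^{-1}$ defines an $F$-form of $Q_{\Fb}$. This form has a maximal torus defined over $F$ \cite[18.2]{Bor}. After modifying $\xi$ by an element of $Q(\Fb)$, we may therefore assume that the twisted action preserves $T_{\Fb}$, where $T$ is a maximal torus of $Q$ over $C$.

Write $\xi_\sigma=q_\sigma g_\sigma$ with $q_\sigma\in Q(\Fb)$ and $g_\sigma\in G(C)$. Multiplying $g_\sigma$ on the left by an element of $Q(C)$, we arrange that $g_\sigma\sigma(T)g_\sigma^{-1}=T$. Then $q_\sigma$ normalizes $T$. The identity component $P$ of the normalizer of $T$ in $Q$ is a Cartan subgroup. Thus $P$ is a connected solvable subgroup of $Q$ over $C$, the twisted action preserves $P_{\Fb}$, and $\xi$ has values in $P(\Fb)G(C)$.

We finish by induction on the dimension of a subgroup $P$ with these three properties. If $P$ is trivial we are done. Otherwise put $P'=[P,P]$ and
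\[
Z=(P/P')(\Fb)\,/\,(P/P')(C).
\]
This is a $\Q$-vector space, because $\Fb/C$ and $\Fb^\times/C^\times$ are. Write $\xi_\sigma=p_\sigma g_\sigma$ with $p_\sigma\in P(\Fb)$ and $g_\sigma\in G(C)$. The map $g\mapsto g_\sigma\sigma(g)g_\sigma^{-1}$ preserves $P(C)$, and on $(P/P')(\Fb)$ it agrees with the twisted action. So the twisted action passes to $Z$. The class of $p_\sigma$ in $Z$ does not depend on the factorization. The identity
\[
\xi_{\sigma\tau}=p_\sigma\cdot g_\sigma\sigma(p_\tau)g_\sigma^{-1}\cdot g_\sigma\sigma(g_\tau)
\]
shows that these classes form a cocycle, which is a coboundary by Lemma \ref{average}. Modifying $\xi$ by a suitable element of $P(\Fb)$, we obtain a cocycle with values in $P'(\Fb)G(C)$. Its twisted action still preserves $P_{\Fb}$, hence $P'_{\Fb}$, and the induction applies.
\end{proof}

A {\bf $\partial$-Lie algebra} is a differential module $(\g,D)$ with a Lie bracket such that $D[x,y]=[Dx,y]+[x,Dy]$. If $\g$ is semisimple, every ideal is perfect and hence stable under $D$. Over $\Fb$, we call a $\partial$-Lie algebra {\bf irreducible} if it is simple as a Lie algebra and irreducible as a differential module. Over $F$, we call $\g$ {\bf primitive} if it is simple as a Lie algebra and the simple ideals of $\g\otimes\Fb$ are irreducible and pairwise non-isomorphic $\partial$-Lie algebras.

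\begin{lem}\label{primitive}
\begin{enumerate}
\item Every irreducible $\partial$-Lie algebra over $\Fb$ occurs as an ideal of $\g\otimes\Fb$ for a primitive $\g$, and $\g$ is unique up to isomorphism.
\item If $(\g,D)$ is primitive, there is a minimal $\Gamma$-group $S$ with $\g\cong\s_F$ as Lie algebras. Under any such isomorphism, $D=\partial-\ad A$ for some $A\in\s_F$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $\h$ be irreducible. By Schur's lemma an automorphism of $\h$ is a scalar, and the scalar is $1$ because it preserves the bracket. Since $\h$ is defined over a finite extension of $F$, it has finitely many $\Gamma$-conjugates up to isomorphism. Let $\overline{\g}$ be their direct sum, each taken once. It is isomorphic to all its conjugates and has no nontrivial automorphism. So every $\sigma\in\Gamma$ lifts to exactly one $\sigma$-semilinear automorphism of $\overline{\g}$. By uniqueness these lifts form an action, and on an open subgroup they agree with the action given by a model over a finite extension. The invariants form a primitive $\g$. Any other solution $\g'$ satisfies $\g'\otimes\Fb\cong\overline{\g}$, and this isomorphism is equivariant, again by uniqueness.

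(2) The Lie algebra $\g$ is the twist of a split semisimple Lie algebra $\s_0$ over $\Q$ by a cocycle in $\Aut(\s_0)(\Fb)$. By Lemma \ref{constant} with $Q=G$, we may take the cocycle in $\Aut(\s_0)(C)$. It defines a semilinear action on $\s=\s_0\otimes C$, and hence on the simply connected group $S$, with $\s_F\cong\g$. As $\g$ is simple, $S$ is minimal. Finally, $\partial-D$ is an $F$-linear derivation of a semisimple Lie algebra, so it is inner.
\end{proof}

\section{The category of differential modules}\label{structure}

In this section $F$ is an arbitrary differential field. We construct a standard group from $F$, beginning with its reductive part.

The logarithmic derivatives form a $\Gamma$-stable $\Q$-subspace of $\Fb$. Put
\[
X=\Fb\,/\,\{\partial f/f : f\in\Fb^\times\},\qquad T=\Spec C[X].
\]
Choose a $\Gamma$-equivariant $\Q$-linear section $A_T:X\to\Fb$. It is an element of $\ft_F=\Hom(X,\Fb)^\Gamma$. Next, let $(\g_i)_{i\in I}$ represent the isomorphism classes of primitive $\partial$-Lie algebras over $F$. For each $i$, choose $S_i$ and $A_i$ as in Lemma \ref{primitive}(2). Put
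\[
L=T\times\prod_{i\in I}S_i,\qquad A_L=(A_T,(A_i)_{i\in I}),\qquad \Phi_L=\Phi_{A_L}.
\]

\begin{prop}\label{reductive}
The functor $\Phi_L:\Rep(L\rtimes\Gamma)\to\Diff(F)$ is fully faithful, and every irreducible differential module lies in its essential image.
\end{prop}
\begin{proof}
For a representation $V$ of $L$ put $\Phib(V)=(V\otimes_C\Fb,\partial-A_L)$. We prove both assertions for $\Phib$ and then descend.

\emph{Step 1: $\Phib$ is fully faithful.} Any two representations factor through a quotient $L'=T'\times S^1\times\dots\times S^r$, where $T'$ is a torus and the $S^l$ are distinct simple factors of the groups $S_i$. Let $H\subset L'$ be the Galois group given by (P1). It is connected, and it suffices to show that $H=L'$.

If a character $\chi$ of $T'$ is trivial on $H$, then $A_T(\chi)$ is a logarithmic derivative, so $\chi=0$. Thus $H$ maps onto $T'$. The group $H$ acts irreducibly on $\s^l$, and the image of $\h$ in $\s^l$ is an invariant subspace. This image is nonzero, since otherwise $H$ would act trivially. So $\h\to\s^l$ is surjective.

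Suppose two of these surjections had the same kernel. We would obtain an $H$-equivariant isomorphism of Lie algebras $\s^l\cong\s^{l'}$, and hence an isomorphism of $\partial$-Lie algebras $\Phib(\s^l)\cong\Phib(\s^{l'})$. This is excluded by the definition of primitivity and by Lemma \ref{primitive}(1). The kernels are therefore distinct, and as the $\s^l$ are simple, $\h$ maps onto $\bigoplus\s^l$. It follows that $[\h,\h]=\bigoplus\s^l$, and so $H=L'$.

\emph{Step 2: every irreducible module $M$ over $\Fb$ is in the essential image of $\Phib$.} By (P2), $M=(V\otimes\Fb,\partial-B)$ with $B\in\h\otimes\Fb$, where the connected Galois group $H$ acts faithfully and irreducibly on $V$. So $\h$ is the direct sum of simple ideals $\h_l$ and a centre acting by scalars, and $V=\bigotimes V_l$ for representations $V_l$ of the $\h_l$. Writing $B=b+\sum B_l$, we get
\[
M\cong(\Fb,\partial-b)\otimes\bigotimes_l\,(V_l\otimes\Fb,\partial-B_l).
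\]
The first factor is the image of the character of $T$ given by the class of $b$.

The $\partial$-Lie algebra $(\h_l\otimes\Fb,\partial-\ad B_l)$ is irreducible, since $H$ acts irreducibly on $\h_l$. By Lemma \ref{primitive}(1) there are a simple factor $S'$ of some $S_i$ and an isomorphism $\theta$ from $(\s'\otimes\Fb,\partial-\ad A')$ onto it, where $A'$ is the component of $A_i$ in $\s'\otimes\Fb$. Every component of the automorphism group of $\h_l$ has a $C$-point. Hence $\theta=\Ad(g)\circ\theta_0$, where $\theta_0:\s'\to\h_l$ is an isomorphism over $C$ and $g$ is an $\Fb$-point of the simply connected group of $\h_l$. That $\theta$ commutes with the derivations means
\[
B_l=\Ad(g)\theta_0(A')+\partial(g)g^{-1}.
\]
So $g$ defines an isomorphism from $\Phib(\theta_0^*V_l)$ onto $(V_l\otimes\Fb,\partial-B_l)$.

\emph{Step 3: descent.} Taking $\Gamma$-invariants in Step 1 shows that $\Phi_L$ is fully faithful. Let $M$ be irreducible over $F$. The socle of $M\otimes\Fb$ is $\Gamma$-stable, so $M\otimes\Fb$ is semisimple. By Step 2 we may write $M\otimes\Fb=\Phib(V)$.

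For $\sigma\in\Gamma$ let $V^\sigma$ be the conjugate representation of $L$. Since $A_L$ is invariant, $\Phib(V^\sigma)$ is the $\sigma$-conjugate of $\Phib(V)$. The action of $\sigma$ on $M\otimes\Fb$ is thus an isomorphism $\Phib(V^\sigma)\to\Phib(V)$. By Step 1 it comes from an isomorphism $V^\sigma\to V$. Hence $\Gamma$ preserves $V\subset V\otimes\Fb$ and turns it into an object of $\Rep(L\rtimes\Gamma)$ with $\Phi_L(V)=M$.
\end{proof}

We now add the unipotent part. Let $V$ run through representatives of the simple objects of $\Rep(L\rtimes\Gamma)$. The space $H^1(\Phi_LV)$ is a left module over the division algebra $\End(V)$. Choose elements $m_j\in V_F$, $j\in J_V$, whose classes form a basis. Let $J$ be the disjoint union of the $J_V$, and put $V_j=V$ for $j\in J_V$. This defines a standard group $N=U\rtimes L$ and an element
\[
A=A_L+\sum_{j\in J}m_j\in\mathfrak{n}_F .
\]
The sum is finite in every algebraic quotient of $N$. We write $\Phi=\Phi_A$.

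\begin{theo}\label{general}
The functor $\Phi:\Rep(N\rtimes\Gamma)\to\Diff(F)$ is an equivalence of $K$-linear tensor categories.
\end{theo}
\begin{proof}
To an object $W=(V,(\phi_j))$ we attach the two-term complex
\[
\cK(W):\quad \Hom(\one,V)\longrightarrow\bigoplus_{j\in J}\Hom(V_j,V),\qquad x\mapsto\big(u\mapsto\phi_j(u)x\big)_j ,
\]
where morphisms are taken in $\Rep(L\rtimes\Gamma)$. It is an exact functor of $W$ by Lemma \ref{average}, and $H^0\cK(W)=\Hom(\one,W)$. The derivation of $\Phi W$ is $D=\partial-A_L-\sum\phi_j(m_j)$. Therefore the maps
\[
x\mapsto x\otimes1,\qquad (\psi_j)\mapsto-\sum_j\psi_j(m_j)
\]
define a natural morphism from $\cK(W)$ to the complex $D:\Phi W\to\Phi W$.

We claim that it is a quasi-isomorphism. If $W$ is simple, then $U$ acts trivially and the differential of $\cK(W)$ is zero. The map on $H^0$ is then bijective by Proposition \ref{reductive}, and the map on $H^1$ is bijective by the choice of the $m_j$. The general case follows from the five lemma, by induction on the length of $W$.

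The statement on $H^0$, applied to $W_2^*\otimes W_1$, shows that $\Phi$ is fully faithful. The essential image contains the irreducible modules, so it remains to see that it is closed under extensions. Let $M$ be an extension of $\Phi W_2$ by $\Phi W_1$. After choosing an $F$-linear splitting, the derivation of $M$ is block triangular, with an off-diagonal entry $b\in\Phi(W_2^*\otimes W_1)$. Changing the splitting alters $b$ by an arbitrary element of the image of $D$. By the statement on $H^1$ we may assume that $b=-\sum\psi_j(m_j)$. Then $M=\Phi W$, where $W$ is the direct sum of $W_1$ and $W_2$ as an object of $\Rep(L\rtimes\Gamma)$, and $V_j$ acts through
\[
\begin{pmatrix}\phi_{1,j}&\psi_j\\0&\phi_{2,j}\end{pmatrix}.\qedhere
\]
\end{proof}

The next statement contains Corollary \ref{intro.exist}. Sections are understood to be continuous homomorphisms.

\begin{cor}\label{exist}
\begin{enumerate}
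\item $\Diff(F)$ has a fibre functor over $K$ if and only if $\Gamma\to\Gamma_K$ has a section $s$. In this case the $K$-form of $N\rtimes\Gamma_0$ defined by $s$ is an absolute differential Galois group of $F$.
\item Every linear differential equation over $F$ has a Picard-Vessiot ring if and only if $\Gal(F'C/F)\to\Gamma_K$ has a section for every finite Galois extension $F'/F$.
\end{enumerate}
\end{cor}
\begin{proof}
A module has a Picard-Vessiot ring if and only if the Tannakian subcategory which it generates has a fibre functor over $K$ \cite[Section 9]{Del}.

Given a section $s$ of $\Gamma\to\Gamma_K$, the functor $W\mapsto W^{s(\Gamma_K)}$ is a fibre functor on $\Rep(N\rtimes\Gamma)$. Since $\Gamma=\Gamma_0\rtimes s(\Gamma_K)$, it identifies this category with the representations of the stated $K$-form. On a single object $W$, and on the subcategory generated by $W$, the group $\Gamma$ acts through some $\Gal(F'C/F)$. So a section at this level gives a fibre functor on the subcategory.

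Conversely, let $E=\Fb$ in (1) and $E=F'C$ in (2), and put $\Delta=\Gal(E/F)$. Let $\omega$ be a fibre functor over $K$ on $\Diff(F)$, respectively on the subcategory generated by the module $F'$. In both cases $E$ is a union of objects on which $\omega$ is defined. The spectrum of the algebra $\omega(E)$ is a $\Delta$-torsor over $K$, and $\omega(E)$ contains $\omega(FC)=C$. Choose a $C$-algebra homomorphism $x:\omega(E)\to C$. For $\tau\in\Gamma_K$ there is a unique $s(\tau)\in\Delta$ with $\tau\circ x=x\circ s(\tau)$, and $s$ is a section.
\end{proof}

Theorem \ref{general} also describes all Picard-Vessiot rings. Let $G$ be a linear algebraic group over $K$, so that $G_C$ is a $\Gamma$-group. For a cocycle $\rho:\Gamma\to G(C)$, let ${}_\rho G$ be the $\Gamma$-group $G_C$ with the action $g\mapsto\rho_\sigma\sigma(g)\rho_\sigma^{-1}$. Let $\varphi:N\to{}_\rho G$ be a homomorphism of $\Gamma$-groups. We let $N$ act on the scheme $G_C$ by left translation through $\varphi$, and $\Gamma$ by $g\mapsto\rho_\sigma\sigma(g)$. Then $C[G]$ is a union of objects of $\Rep(N\rtimes\Gamma)$, and we obtain a differential $F$-algebra
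\[
R(\rho,\varphi)=\Phi(C[G]).
\]
Right translation makes its spectrum a $G$-torsor over $F$ with cocycle $\rho$, and $G$ acts by differential automorphisms.

We call a $G$-torsor $Y$ over $F$ {\bf geometrically connected} if $Y\times_KC$ is connected. Equivalently, its cocycle maps $\Gamma_0$ onto $\pi_0(G_C)$.

\begin{prop}\label{dictionary}
Every Picard-Vessiot ring with group $G$ is of the form $R(\rho,\varphi)$. The ring $R(\rho,\varphi)$ is a Picard-Vessiot ring with group $G$ if and only if its spectrum is geometrically connected and $\varphi(N)=G_C^0$.
\end{prop}
\begin{proof}
A Picard-Vessiot ring $R$ is a union of differential modules. So $R=\Phi(\mathcal A)$ for a $C$-algebra $\mathcal A$ with actions of $N$ and $\Gamma$ and a coaction of $G$ which commutes with both. Since $\mathcal A\otimes_C\Fb=R\otimes_F\Fb$, the spectrum of $\mathcal A$ is a $G_C$-torsor. A $C$-point identifies it with $G_C$. Automorphisms which commute with right translations are left translations, so the actions come from a pair $(\rho,\varphi)$.

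Now let $R=R(\rho,\varphi)$. On $\Gamma_0$ the cocycle $\rho$ is a homomorphism with finite image. As $N$ is connected, the two conditions together say that the closed subgroup $G'=\varphi(N)\rho(\Gamma_0)$ equals $G_C$.

If $G'=G_C$, then $C[G]$ has no nontrivial ideal stable under $N$ and $\Gamma$, and its ring of invariants is $K$. By Theorem \ref{general}, $R$ is $\partial$-simple with constants $K$. Let $V$ be a faithful representation of $G$ and put $M=(R\otimes_KV)^G$. The matrix of the isomorphism $M\otimes_FR\cong R\otimes_KV$ is a fundamental matrix. It generates $R$, because it embeds the torsor into $\GL(V)_F$. So $R$ is a Picard-Vessiot ring. Its Galois group contains $G$, and the two groups coincide since $\Spec R$ is a torsor under both.

If $G'\ne G_C$, the ideal of $G'$ is stable under $N$ and $\Gamma_0$. It yields a nontrivial differential ideal of $R\otimes_KC$. For a Picard-Vessiot ring this is impossible \cite[Section 2]{BHHP}.
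\end{proof}

\section{Regular places and examples}\label{places}

The multiplicities in Theorem \ref{general} depend on $F$. For $F=\C((z))$, for instance, all Galois groups have solvable identity component, and $I$ is empty. We now introduce a condition under which the multiplicities are as large as possible.

A {\bf regular place} of $F$ is a discrete valuation $v$, with residue field $k_v$ of characteristic zero, such that $\partial$ preserves the valuation ring $\cO_v$ but not its maximal ideal. The derivative of a uniformizer is then a unit. Consider the Taylor map
\[
\iota_v:\cO_v\longrightarrow k_v[[t]],\qquad f\mapsto\sum_{n\ge0}\overline{\partial^nf}\,\frac{t^n}{n!},
\]
where the bar denotes the residue class. It is a differential homomorphism which preserves uniformizers and induces the identity on $k_v$. So it identifies the completion of $F$ with $(k_v((t)),d/dt)$. We fix an extension to a differential embedding
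\[
\iota_v:\Fb\longrightarrow\cP_v=\bigcup_{n\ge1}\overline{k}_v((t^{1/n})).
\]
It maps $C$ into $\overline{k}_v$. The place $v$ splits completely in a finite Galois extension $F'/F$ if and only if $\iota_v(F')\subset k_v((t))$. A differential module whose matrix has entries in $\cO_v$ has a fundamental matrix in $\GL_n(k_v[[t]])$.

\begin{defi}
The field $F$ has {\bf enough regular places} if, for every finite Galois extension $F'/F$ and every subset $\Sigma\subset F$ with $|\Sigma|<|F|$, there is a regular place $v$ which splits completely in $F'$ and satisfies $\Sigma\subset\cO_v$.
\end{defi}

There are then infinitely many such places, as one sees by adding inverses of uniformizers to $\Sigma$. By passing to the coefficients of minimal polynomials, we may also allow $\Sigma\subset\Fb$ and require that $\Sigma$ be integral over $\cO_v$.

\begin{lem}\label{criterion}
Suppose that every finite Galois extension $F'/F$ has a nonconstant primitive element $\theta$ and a set of $|F|$ discrete valuations $w$, trivial on $K$, such that:
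\begin{enumerate}
\item each $\cO_w$ is stable under $\partial$;
\item for each $w$ there is $c_w\in K$ with $w(\theta-c_w)>0$;
\item each nonzero element of $F'$ is a unit at all but finitely many $w$.
\end{enumerate}
Then $F$ has enough regular places.
\end{lem}
\begin{proof}
Let $p$ be the minimal polynomial of $\theta$ over $F$, and let $\Sigma$ be given. By (3) we can choose $w$ such that $\Sigma$ and the coefficients of $p$ lie in $\cO_w$, and $\partial\theta$ and the discriminant of $p$ are units. Then $w$ is regular, since $\partial(\theta-c_w)$ is a unit. Let $v$ be its restriction to $F$. The residue of $c_w$ is a simple root of $p$ in $k_v$. By Hensel's lemma $p$ has a root in the completion of $F$, so $v$ splits completely in $F'$. In particular $w$ is unramified over $v$, and $v$ is regular.
\end{proof}

The following fields have enough regular places.

\subsection{Finitely generated fields}\label{ex.fg}
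Let $F\neq K$ be finitely generated over $K$ as a differential field. Then $|F|=|K|$. Let $\theta$ be a nonconstant primitive element of $F'/F$. The field $F'$ is the fraction field of a differential subring $\mathcal S\ni\theta$ which is a polynomial ring, in possibly infinitely many variables, over a regular finitely generated $K$-algebra. If $F$ is finitely generated as a field, it suffices to invert one element in a finitely generated subalgebra. In general, the structure theorem of \cite{Tre} states that a differentially finitely generated domain over $K$ becomes a polynomial ring over a finitely generated $K$-algebra after inverting one element. Inverting a further element achieves regularity.

The ring $\mathcal S$ is a Krull domain. The element $\theta$ is transcendental over $K$ and lies in a finitely generated retract of $\mathcal S$. By Chevalley's theorem, $\theta-c$ is a nonunit for all but finitely many $c\in K$. For each such $c$, choose a prime of height one containing $\theta-c$. These primes are distinct, and their valuations satisfy the hypotheses of Lemma \ref{criterion}.

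\subsection{Meromorphic functions}
Let $F$ be the field of meromorphic functions on a domain in $\C$, with $\partial=d/dz$. The points of the domain are $|F|$ regular places. Each element of $F$ has at most countably many zeros and poles. So $\Sigma$ and the ramification of $F'/F$ exclude fewer than $|F|$ points. The remaining points split completely, since their residue field is $\C$.

\subsection{The field $k((x,y))$}\label{ex.series}
Let $F$ be the fraction field of $k[[x,y]]$, with $\partial=\partial/\partial x$ and $K=k((y))$. The integral closure $\mathcal S$ of $k[[x,y]]$ in $F'$ is a normal noetherian local domain of dimension two. Let $\theta_0\in\mathcal S$ be a primitive element, and let $\theta$ be a nonconstant one among $x+y\theta_0$ and $x^2+y\theta_0$. It lies in the maximal ideal, but in no prime of height one which contains $y$. So for each $c\in yk[[y]]$ there is a prime of height one which contains $\theta-c$ but not $y$. These $|F|$ primes are distinct. Omit the finitely many which ramify over $k[[x,y]]$, and apply Lemma \ref{criterion} to the others.

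\section{Local equations and Galois groups}\label{local}

We need local conditions which survive approximation and which force a simple group to be the whole Galois group. The first lemma is well known.

\begin{lem}\label{stable}
Let $k$ be a field and $A\in\Mat_n(k((t)))$. If $e$ is large and $B\in t^e\Mat_n(k[[t]])$, then $\partial-A$ and $\partial-A-B$ define isomorphic differential modules over $k((t))$.
\end{lem}
\begin{proof}
Put $\Lambda=\Mat_n(k[[t]])$ and $D=\partial-\ad A$. We claim that there is $c$ with $t^e\Lambda\subset D(t^{e-c}\Lambda)$ for all large $e$. A cyclic vector reduces the equation $Dy=b$ to a scalar equation $\mathcal L y_0=b_0$ with $\mathcal L\ne0$. Here $b_0$ is obtained from $b$, and $y$ from $y_0$ and $b$, by fixed linear differential operators. There are an integer $d$ and a nonzero polynomial $p$ such that $\mathcal Lt^e=p(e)t^{e+d}$ up to terms of higher order. So $\mathcal L$ maps $t^ek[[t]]$ onto $t^{e+d}k[[t]]$ for large $e$, and the claim follows.

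For large $e>c$ we can now solve $Dy_1=B$ and $Dy_{i+1}=By_i$ with $y_i\in t^{i(e-c)}\Lambda$. The matrix $g=1+\sum y_i$ is invertible and satisfies $\partial g=(A+B)g-gA$.
\end{proof}

Let $\s$ be a simple Lie algebra of rank $r$ over $C$, with adjoint group $S$. We construct two elements $B_1,B_2\in\s\otimes C[t,t^{-1}]$. For an algebraically closed field $k\supset C$, let $M_i$ be the module $(\s\otimes k((t)),\partial-\ad B_i)$ and $H_i$ its Galois group.

\begin{lem}\label{models}
The elements $B_1$ and $B_2$ can be chosen so that the following holds for all $k$.
\begin{enumerate}
\item $H_1^0$ is a torus of dimension $r$, and $M_1$ has no nonzero horizontal vector.
\item $H_2\cong\mathbb G_a$, and its Lie algebra is spanned by a nilpotent endomorphism with kernel of dimension $r$.
\end{enumerate}
\end{lem}
\begin{proof}
For (2) take $B_2=\nu/t$ with $\nu$ regular nilpotent. A fundamental matrix is $\exp(\log(t)\ad\nu)$.

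For (1), let $T_0\subset S$ be a maximal torus, and let $w$ be a lift of a Coxeter element to its normalizer. Then $w$ fixes no nonzero vector of $\ft_0$, and it has finite order $m$. Fix a primitive $m$-th root of unity $\zeta$. As $w$ lies in some maximal torus, $w=\lambda(\zeta)$ for a cocharacter $\lambda$ of $S$. Choose a basis $a_1,\dots,a_r$ of $\ft_0$ and distinct positive integers $n_i$ with $\Ad(w)a_i=\zeta^{n_i}a_i$. With $u^m=t$, put
\[
B'=t^{-1}\sum_i u^{-n_i}a_i,\qquad B_1=\Ad(\lambda(u))B'+\partial(\lambda(u))\lambda(u)^{-1}.
\]
Let $\gamma$ act on $\s\otimes k((u))$ by $\Ad(w)$ on $\s$ and by $u\mapsto\zeta u$. It fixes $B'$. Decomposing $\s$ into weight spaces of $\lambda$, we see that $\Ad(\lambda(u))$ maps the fixed points of $\gamma$ onto $\s\otimes k((t))$. Hence $B_1\in\s\otimes C[t,t^{-1}]$, and $M_1$ is isomorphic to the module of $\gamma$-invariants in $(\s\otimes k((u)),\partial-\ad B')$.

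For a nontrivial character $\chi$ of $T_0$, the element $d\chi(B')$ does not lie in $t^{-1}k[[u]]$, so it is not a logarithmic derivative. The Galois group over $k((u))$ is therefore $T_0$, and the space of horizontal vectors is $\ft_0\otimes k$. No nonzero element of this space is fixed by $\gamma$. Together with (P3) this gives (1).
\end{proof}

\begin{prop}\label{force}
Let $E$ be a differential field with constants $C$, let $A\in\s\otimes E$, and put $M=(\s\otimes E,\partial-\ad A)$. Suppose that for $i=1,2$ there is a differential embedding $E\to k_i((t))$, with $k_i$ algebraically closed, under which $M$ becomes isomorphic to $M_i$ as a differential module. Then the Galois group of $M$ is $S$.
\end{prop}
\begin{proof}
Let $H\subset S$ be the Galois group. By (P3), $H_{k_i}$ contains $H_i$. So $H$ has rank $r$, and $\h\otimes k_2$ contains a regular nilpotent element $\nu$ of $\s\otimes k_2$.

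Choose a Borel subgroup of $H^0_{k_2}$ whose Lie algebra contains $\nu$. It contains a maximal torus of $S_{k_2}$ and lies in a Borel subgroup of $S_{k_2}$. For this torus and this Borel subgroup, $\nu$ has a nonzero component in every simple root space. As $\h\otimes k_2$ is stable under the torus, it contains all simple root spaces. So $\h$ is a parabolic subalgebra.

Suppose that $\h\neq\s$. Then $x\mapsto\tr(\ad x|_{\h})$ is a nonzero $H$-invariant linear form on $\h$. The group $H_1$ is linearly reductive, so it fixes a nonzero vector of $\h\otimes k_1$. This gives a nonzero horizontal vector of $M_1$, a contradiction.
\end{proof}

\section{The absolute differential Galois group}\label{main}

By Section \ref{ex.fg}, the following theorem contains Theorem \ref{intro.main}.

\begin{theo}\label{maintheo}
Suppose that $F$ has enough regular places, and put $\kappa=|F|$. Then the choices in Section \ref{structure} can be made so that $N\cong N_\kappa$. Consequently,
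\[
\Diff(F)\simeq\Rep(N_\kappa\rtimes\Gamma).
\]
\end{theo}
\begin{proof}
The sets $X$, $I$ and $J_V$ have cardinality at most $\kappa$. So only lower bounds have to be proved.

\emph{The torus.} Let $W$ be an irreducible representation of $\Delta=\Gal(F'/F)$ over $\Q$, where $F'/F$ is finite Galois. Suppose that $W$ has multiplicity less than $\kappa$ in $X$. Then the isotypic component $X_W$ is spanned by the classes of a set $\Sigma\subset\Fb$ with $|\Sigma|<\kappa$. Choose a regular place $v$ which splits completely in $F'$ and at which $\Sigma$ is integral.

The embeddings $\iota_v\circ\sigma$, $\sigma\in\Delta$, define distinct valuations of $F'$. By weak approximation there is $a\in F'$ such that $\iota_v(a)$ has a pole of order two and $\iota_v(\sigma a)$ has no pole for $\sigma\ne1$. In $\cP_v$, logarithmic derivatives have poles of order at most one, and conjugates of elements of $\Sigma$ have no pole. Hence the classes of the $\sigma a$ are linearly independent modulo $X_W$. So $X/X_W$ contains the regular representation of $\Delta$, and therefore $W$. This is a contradiction.

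\emph{The semisimple part.} For a minimal $\Gamma$-group $S$, let $I_S$ be the set of $i\in I$ such that $\g_i\cong\s_F$ as Lie algebras. We claim that $|I_S|=\kappa$. Suppose that $|I_S|<\kappa$. Choose a basis of each $\g_i$, $i\in I_S$, and let $\Sigma$ be the set of entries of the resulting matrices of $D$. Then $|\Sigma|<\kappa$.

Let $\s^1,\dots,\s^n$ be the simple ideals of $\s$. For each $\s^l$ choose a $C$-basis, and elements $B^l_1,B^l_2$ as in Lemma \ref{models}. Let $F'/F$ be a finite Galois extension such that $\Gal(\Fb/F')$ fixes all basis vectors and $F'$ contains the coefficients of all $B^l_i$ in these bases. Then $\s_F\otimes_FF'$ is the $F'$-span of the basis vectors. Choose $2n$ distinct regular places $v(l,i)$ which split completely in $F'$ and at which $\Sigma$ is integral. For each of these places $v$, the map $\iota_v$ identifies $\s_F\otimes_Fk_v((t))$ with the $k_v((t))$-span of the basis vectors, and this span contains the $B^l_i$. By weak approximation there is $A'\in\s_F$ whose image at $v(l,i)$ is as close to $B^l_i$ as we wish, for all $l$ and $i$.

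Over $E=F'C$, the $\partial$-Lie algebra $(\s_F,\partial-\ad A')$ is the direct sum of ideals $M^l=\s^l\otimes E$. For our places we have $\iota_v(E)\subset\overline{k}_v((t))$. By Lemma \ref{stable} and Proposition \ref{force}, the Galois group of $M^l$ is the adjoint group of $\s^l$. This group is connected, so $M^l\otimes\Fb$ is irreducible.

Now let $v=v(l,2)$. By (P3) and Lemma \ref{models}(2), the module $M^l$ is nontrivial over $\cP_v$. The other ideals $M^{l'}$ become trivial over $\cP_v$, because the corresponding components of $A'$ have no pole at $v$. The $\g_i$ with $i\in I_S$ become trivial as well. So the $M^l\otimes\Fb$ are pairwise non-isomorphic, and $(\s_F,\partial-\ad A')$ is primitive but not isomorphic to any $\g_i$ with $i\in I_S$. This contradiction proves the claim.

A minimal $\Gamma$-group is given by a root system and a cocycle on a finite quotient of $\Gamma$, with values in the $C$-points of an algebraic group. So there are at most $\kappa$ isomorphism classes $S$. Arrange the pairs $(S,\alpha)$ with $\alpha<\kappa$ in a sequence of length $\kappa$, and recursively choose distinct elements $i(S,\alpha)\in I_S$. For $i=i(S,\alpha)$ take $S_i=S$. For the remaining $i$ take any $S_i$ allowed by Lemma \ref{primitive}(2). Then every minimal group occurs exactly $\kappa$ times.

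\emph{The unipotent part.} Let $V$ be a simple object of $\Rep(L\rtimes\Gamma)$ and $M=\Phi_LV$. Since $\End(V)$ has finite dimension over $K$, it suffices to show that $\dim_KH^1(M)\ge\kappa$. Suppose that $H^1(M)$ is spanned by the classes of fewer than $\kappa$ elements of $M$. Fix a basis $e_1,\dots,e_d$ of $M$. Choose a regular place $v$ at which the matrix of $D$ and the coordinates of these elements are integral.

The $k_v[[t]]$-lattice spanned by the $e_i$ has a horizontal basis. Taking the coefficients of $t^{-1}$ in this basis defines a $K$-linear map $M\to k_v^d$. It vanishes on $DM$ and on the given elements, hence on $M$. But it does not vanish on $\pi^{-1}e_1$, where $\pi\in F$ is a uniformizer at $v$. This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{intro.class}]
We have $|F_1|=|K|=|F_2|$, so the condition is sufficient by Theorem \ref{maintheo}.

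For the converse, recall that a $\partial$-simple ring containing $\Q$ is a domain \cite[Lemma 2.2]{Dyc}. So the nonzero commutative algebras in $\Diff(F_i)$ without nontrivial ideals are exactly the finite field extensions of $F_i$. A $K$-linear tensor equivalence therefore carries $\Fb_1$ to an algebraic closure of $F_2$, and the subalgebra $C\otimes_K\one$ to $C\otimes_K\one$. The automorphism groups of these algebraic closures are then isomorphic over $\Gamma_K$.
\end{proof}

Suppose that $K$ is a subfield of a finitely generated extension of $\Q_p$ and that $F_1,F_2$ are finitely generated as fields. By Mochizuki's theorem \cite[Theorem B]{Moc}, the condition in Corollary \ref{intro.class} then means that $F_1$ and $F_2$ are $K$-isomorphic as fields. In this situation $\Diff(F)$ determines the field $F$, and it retains nothing of the derivation beyond its constants.

\section{Embedding problems}\label{embedding}

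We first show that $N_\kappa$ has the lifting property of a free object among connected $\Gamma$-groups. Here $\kappa$ is any infinite cardinal.

\begin{prop}\label{lift}
Let $\beta:G\to H$ be an epimorphism of connected algebraic $\Gamma$-groups. Every epimorphism of $\Gamma$-groups $\varphi:N_\kappa\to H$ lifts to an epimorphism of $\Gamma$-groups $N_\kappa\to G$.
\end{prop}
\begin{proof}
The unipotent radical of $H$ is $U_H=\varphi(U)$, and $\varphi(L)$ is a Levi subgroup. Let $M$ be a $\Gamma$-stable Levi subgroup of $\beta^{-1}(\varphi(L))^0$. Since $\beta$ maps the unipotent radical $U_G$ of $G$ onto $U_H$, the group $M$ is a Levi subgroup of $G$, and $\beta(M)=\varphi(L)$. Write $M$ as an almost direct product $M_1M_2$ of $\Gamma$-stable connected normal subgroups, with $M_2=\ker(\beta|_M)^0$. For the central torus this uses Maschke's theorem. Then $M_1\to\varphi(L)$ is an isogeny.

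There is a $\Gamma$-stable decomposition $L=L_1\times L_2$ such that $\varphi(L_2)=1$, where $L_1$ involves only finitely many $S_i$ and a finite-dimensional subspace of $X$. The $S_i$ are simply connected and this subspace is uniquely divisible. So $\varphi|_{L_1}$ lifts uniquely, hence equivariantly, to an epimorphism $L_1\to M_1$.

All multiplicities in $L_2$ are still equal to $\kappa$. The simply connected cover of the derived group of $M_2$ is a finite product of minimal groups, and the character group of the central torus of $M_2$ embeds equivariantly into that of $L_2$. So there is an equivariant epimorphism $L_2\to M_2$. The product of the two maps is an epimorphism $L\to M$ which lifts $\varphi|_L$.

Now $\fu_G\to\fu_H$ is an epimorphism in the semisimple category $\Rep(L\rtimes\Gamma)$. Choose a section. The map $\varphi|_U$ is given by morphisms $\varphi_j:V_j\to\fu_H$, almost all zero. Lift the nonzero ones by the section. Use finitely many of the other $V_j$ to cover the kernel of $\fu_G\to\fu_H$, and send the rest to zero. The images generate $\fu_G$. We obtain an equivariant epimorphism $U\to U_G$ which lifts $\varphi|_U$, and with it the required map.
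\end{proof}

A {\bf differential embedding problem} over $F$ consists of an epimorphism $\beta:G\to H$ of linear algebraic groups over $K$ and a Picard-Vessiot ring $R$ with group $H$. A {\bf solution} is a Picard-Vessiot ring $R'\supset R$ with group $G$ such that restriction to $R$ induces $\beta$. Put $Q=\ker\beta$. A {\bf lift} of the torsor $Y=\Spec R$ is a $G$-torsor $Y'$ over $F$ together with an isomorphism of $H$-torsors $Y'/Q\cong Y$.

\begin{theo}\label{ep}
Suppose that $F$ has enough regular places. A lift $Y'$ of $Y$ is the spectrum of a solution if and only if it is geometrically connected. In particular, an embedding problem with connected kernel is solvable if and only if $Y$ has a lift.
\end{theo}
\begin{proof}
The condition is necessary by Proposition \ref{dictionary}. Conversely, take $N=N_\kappa$ and write $R=R(\rho,\varphi)$. The torsor $Y$ has a point $y\in Y(\Fb)$ with $\sigma(y)=y\rho_\sigma$. Choose $y'\in Y'(\Fb)$ above $y$, and define $\xi$ by $\sigma(y')=y'\xi_\sigma$. Then $\beta\circ\xi=\rho$, so $\xi$ has values in $Q(\Fb)G(C)$. By Lemma \ref{constant} we can change $y'$ within its fibre so that $\xi$ has values in $G(C)$.

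Now $\beta:{}_\xi G^0\to{}_\rho H^0$ is an epimorphism of connected $\Gamma$-groups. By Proposition \ref{lift}, $\varphi$ lifts to an epimorphism $\psi:N_\kappa\to{}_\xi G^0$. The differential ring $R(\xi,\psi)$ contains $R$, and its spectrum is $Y'$. It is a solution by Proposition \ref{dictionary}.

If $Q$ is connected, then $\pi_0(G_C)=\pi_0(H_C)$, and every lift is geometrically connected.
\end{proof}

For example, split embedding problems with connected kernel are solvable over all fields of Section \ref{places}. For $k((x,y))$ this is the connected case of a question raised in the introduction of \cite{BHH}. Taking $H=1$ gives the inverse problem.

\begin{cor}
Suppose that $F$ has enough regular places. Then every connected linear algebraic group over $K$ is a differential Galois group over $F$. All linear algebraic groups over $K$ occur if and only if all finite group schemes over $K$ occur.
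\end{cor}
\begin{proof}
For a connected group use the trivial torsor. A general group $G$ has a finite $K$-subgroup which meets every component of $G_C$ \cite[Theorem 1.1]{Bri}. A geometrically connected torsor under this subgroup induces a geometrically connected $G$-torsor.
\end{proof}

Recall that $K$ is {\bf large} if every smooth $K$-curve with a rational point has infinitely many. Algebraically closed, real closed and $p$-adic fields are large. We use two results on a function field $F$ in one variable over $K$.
\begin{itemize}
\item[(a)] If $K$ is large, every finite split embedding problem over $F$ has a proper regular solution \cite{Pop,HJ}. That is, if $F'/F$ is finite Galois and $\Gal(F'/F)$ acts on a finite group $Q_1$, there is a cocycle $\Gamma\to Q_1$ which maps $\Gal(\Fb/F'C)$ onto $Q_1$.
\item[(b)] If $K$ is real closed or algebraically closed, then $F(\sqrt{-1})$ has cohomological dimension at most one. By Scheiderer's theorem \cite{Sch}, a homogeneous space under a connected linear group over $F$ then has an $F$-point as soon as it has a point over every real closure of $F$.
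\end{itemize}
Our last statement contains Corollary \ref{intro.large}.

\begin{cor}
Let $F$ be a differential function field in one variable over its field of constants $K$, and consider a differential embedding problem over $F$.
\begin{enumerate}
\item If $K$ is large, the problem is solvable if and only if $Y$ has a lift. In particular, every split problem is solvable.
\item If $K$ is real closed, the problem is solvable if and only if $Y$ has a lift over every real closure of $F$. If $K$ is algebraically closed, or if $K$ is real closed and $F$ has no ordering, every problem is solvable.
\end{enumerate}
\end{cor}
\begin{proof}
(1) Let $\xi:\Gamma\to G(\Fb)$ be the cocycle of a lift. The twist of $Q$ by $\xi$ is an algebraic group over $F$. It has a finite $F$-subgroup $Q_1$ which meets every geometric component \cite[Theorem 1.1]{Bri}. Choose a finite Galois extension $F'/F$ such that $\xi$ is trivial on $\Gal(\Fb/F')$ and all points of $Q_1$ are defined over $F'$. Let $\eta:\Gamma\to Q_1(\Fb)$ be as in (a).

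Then $\sigma\mapsto\eta_\sigma\xi_\sigma$ is the cocycle of another lift $Y'$. Consider the image of $\Gamma_0$ in $\pi_0(G_C)$ under this cocycle. It contains the image of $Q$, by the choice of $\eta$. It maps onto $\pi_0(H_C)$, because $Y$ is geometrically connected. So it is all of $\pi_0(G_C)$, and Theorem \ref{ep} applies to $Y'$.

(2) Embed $G$ into $\GL_n$. The group $H$ acts on $\GL_n/Q$ from the right. Twisting by $Y$ gives a homogeneous space $Z$ under $\GL_n$ over $F$. A point of $Z$ over an extension $F_1$ is an $H$-equivariant map $Y_{F_1}\to\GL_n/Q$. Pulling back $\GL_n\to\GL_n/Q$ along such a map gives a lift of $Y_{F_1}$. By Hilbert's Theorem 90, every lift arises in this way. The assertion now follows from (b) and (1).
\end{proof}

\end{document}
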